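# The theta basis of a cluster algebra is determined by the ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** Unistructurality says that the set of cluster variables determines the clusters. We ask what is determined by the ring alone. Gross, Hacking, Keel and Kontsevich conjectured that their theta basis does not depend on the cluster structure. We prove this for all full-rank skew-symmetrizable cluster algebras satisfying the full Fock–Goncharov conjecture: every algebra isomorphism preserves the theta basis, up to a diagonal rescaling. For acyclic quivers and for unpunctured surfaces, among other cases, we prove that the ring determines the clusters themselves. This solves the ring isomorphism problem for these algebras and determines their full automorphism groups.

## 1. Introduction

### 1.1. Previous results

Assem, Schiffler and Shramchenko [ASS2] conjectured that the set of cluster variables determines the clusters. Bazier-Matte and Plamondon [BP] proved this for unpunctured surfaces, using the bracelet basis. Cao and Li [CL] proved it in general. These results take the cluster variables as given.

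Much less is known when only the ring is given. Blanc and Dolgachev [BD] computed all algebra automorphisms in rank two. Zhou [Zh] showed that the ring need not determine the clusters: the upper cluster algebra of the once-punctured torus, with principal coefficients, has two inequivalent cluster structures.

Gross, Hacking, Keel and Kontsevich conjectured that the theta basis is nevertheless intrinsic to the underlying variety [GHKK, Remark 0.16]. Keel and Yu [KY] proved a mirror statement. Under smoothness and affineness assumptions in the skew-symmetric case, the algebra with its theta basis can be constructed intrinsically from the *dual* variety. This does not compare two theta bases as subsets of one ring.

Theta functions are valuatively independent, by Cheung, Magee, Mandel and Muller [CMMM]. Fei [Fe] constructs valuatively independent bases of upper Laurent phenomenon algebras by minimizing Newton polytopes. Valuative independence determines the polytopes of the basis elements, but in general not the elements themselves.

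### 1.2. New results

Let $\mathbb K$ be a field of characteristic zero. A seed $\Sigma=(\mathbf x,\tilde B)$ consists of variables $x_1,\dots,x_N$ and an integer $N\times n$ matrix $\tilde B$ with columns $b_1,\dots,b_n\in M=\mathbb Z^N$. The top $n\times n$ block $B$ satisfies $d_ib_{ij}=-d_jb_{ji}$ for some positive integers $d_i$.

Frozen variables are always inverted. We assume that no column is zero. This is harmless, since a variable with zero column is a unit and may be declared frozen. The seed has *full rank* if its columns are linearly independent.

Write $\mathcal A(\Sigma)\subseteq\mathcal U(\Sigma)$ for the cluster algebra and the upper cluster algebra over $\mathbb K$. Call $\Sigma$ **theta-finite** if all its theta functions $\vartheta_m$, $m\in M$, are Laurent polynomials. They then form a basis of an algebra $R(\Sigma)$, and
$$\mathcal A(\Sigma)\subseteq R(\Sigma)\subseteq\mathcal U(\Sigma).$$
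The *full Fock–Goncharov conjecture* for $\Sigma$ says that $\Sigma$ is theta-finite and $R(\Sigma)=\mathcal U(\Sigma)$. It holds for every full-rank seed with a reddening sequence [GHKK, Proposition 0.14], for example for braid varieties [CG+]. It also holds in Zhou's example.

A **dilation** is an automorphism $x^m\mapsto\lambda(m)x^m$ with
$$\lambda\in\operatorname{Dil}(\Sigma)=\operatorname{Hom}(M/\tilde B\mathbb Z^n,\mathbb K^\times).$$
It multiplies $\vartheta_m$ by $\lambda(m)$. So the theta basis can be intrinsic at best up to dilation.

**Theorem A.** *Let $\Sigma,\Sigma'$ be theta-finite seeds of full rank, and let $\phi:R(\Sigma')\to R(\Sigma)$ be any isomorphism of $\mathbb K$-algebras. There is a unique dilation $\delta$ of $\Sigma'$ such that $\phi\circ\delta$ maps the theta basis of $\Sigma'$ onto that of $\Sigma$.*

*In particular $\operatorname{Aut}_{\mathbb K}R(\Sigma)=\operatorname{Dil}(\Sigma)\rtimes\Gamma$, where $\Gamma$ permutes the theta basis and acts faithfully on $M$ by piecewise linear bijections.*

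A **torus chart** of a domain $R$ is a localization $R[1/f]$ that is a Laurent polynomial ring over $\mathbb K$. The next theorem allows arbitrary frozen rows, including none, and has no rank hypothesis.

**Theorem B.** *Suppose that either*

- *(i) $B$ is mutation equivalent to an acyclic quiver, or*
- *(ii) the $g$-vector cones of the clusters have dense union.*

*Then $\Sigma$ is theta-finite, and the following hold for $R=R(\Sigma)$.*

1. *Every torus chart of $R$ is the Laurent ring of a cluster.*
2. *Let $\Sigma'$ be any seed with $\mathcal A(\Sigma')\subseteq R\subseteq\mathcal U(\Sigma')$. Then $\Sigma'$ and $\Sigma$ have the same clusters, up to multiplying variables by units of $R$. The corresponding matrices $B'$ and $B$ agree up to a sign on each connected component.*

Condition (ii) holds in every finite type, and for every marked surface except the once-punctured closed ones [Yu]. One has $\mathcal A=R=\mathcal U$ in case (i), in finite type, and for surfaces with at least two boundary marked points [Mu1, Mu2]. With [CLS], this equality covers all the algebras considered in [BP].

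**Corollary C.** *Let $\mathcal A$ be the coefficient-free cluster algebra of an acyclic quiver or an unpunctured surface, with exchange matrix $B$.*

1. *Suppose a coefficient-free cluster algebra with exchange matrix $B'$ is isomorphic to $\mathcal A$ as a $\mathbb K$-algebra. Then $B'$ is mutation equivalent to $B$, up to relabelling and a sign on each component.*
2. *$\operatorname{Aut}_{\mathbb K}\mathcal A=\operatorname{Hom}(\operatorname{coker}B,\mathbb K^\times)\rtimes\operatorname{Aut}_{\rm cl}\mathcal A$, where $\operatorname{Aut}_{\rm cl}$ is the group of cluster automorphisms of [ASS1].*

The proofs begin by showing that all torus charts have the same monomial valuations. Marché and Simon [MS] used intrinsic valuations in a similar spirit for character varieties. Valuative independence then places every torus chart inside the scattering diagram, which leads to Theorem B. It also shows that any two theta bases are triangularly related. The main new step is Proposition 5.2, a characterization of the theta basis that survives piecewise linear relabelling. It forces the triangular matrix to be diagonal.

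## 2. Preliminaries

Put $C^\pm=\{m\in M_{\mathbb R}:\pm m_k\ge0\text{ for all }k\le n\}$. Mutation at $k$ replaces $x_k$ by
$$x_k^*=x^{[-b_k]_+-e_k}(1+x^{b_k}).$$

**Lemma 2.1.** *Let $R$ be a ring with $\mathcal A(\Sigma)\subseteq R\subseteq\mathcal U(\Sigma)$, and put $E_k=\mathbb K[x_j^{\pm1}:j\ne k]$ for $k\le n$.*

1. *For $h\in E_k$, we have $h/x_k\in R[x_j^{-1}:j\neq k]$ if and only if $1+x^{b_k}$ divides $h$ in $E_k$.*
2. *We have $x^m\in R$ if and only if $m\in C^+$. The units of $R$ are the nonzero scalar multiples of frozen Laurent monomials.*

*Proof.* The ring $R[x_j^{-1}:j\ne k]$ contains $E_k[x_k,x_k^*]$ and is contained in $E_k[(x_k^*)^{\pm1}]$. Substitute the exchange relation and note that $1+x^{b_k}$ is not a unit of $E_k$. This gives (1) and the first part of (2). Finally, units of $R$ are units of $\mathbb K[\mathbf x^{\pm1}]$, hence scalar multiples of monomials. ∎

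We now state the facts about theta functions that we use. An element *occurs* in a sum if its coefficient is nonzero. We write $[F:\eta]$ for the coefficient of a basis element $\eta$ in $F$.

Let $y_1,\dots,y_n$ be formal variables. For $0\ne\nu\in\mathbb N^n$, put
$$\nu^\perp=\{m\in M_{\mathbb R}:\textstyle\sum_kd_k\nu_km_k=0\}.$$
This hyperplane contains $\tilde B\nu$.

**(F1) Walls** [GHKK, Theorems 1.12 and 1.13]. The scattering diagram is a multiset of walls $(\mathfrak d,1+y^\nu x^{\tilde B\nu})$, finitely many for each $\nu$. Here $\mathfrak d$ is a rational polyhedral cone spanning $\nu^\perp$. Crossing the wall acts by
$$x^m\mapsto x^m(1+y^\nu x^{\tilde B\nu})^{\rho(m)},$$
where $\rho$ is the primitive integral linear form that vanishes on $\nu^\perp$ and is positive on the side one leaves. Each $\nu$ is supported on one connected component of $B$, because wall-crossings of different components commute.

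**(F2) Broken lines** [GHKK, §3]. A broken line is a piecewise linear path from infinity to a generic point $Q$. Each segment carries a monomial $cy^\nu x^m$ and has velocity $-m$. At a wall, the monomial is replaced by a term of its image under wall-crossing.

The series $\vartheta_{p,Q}$ is the sum of the final monomials of the broken lines with initial monomial $x^p$. Its coefficients are nonnegative integers, and the unbent line contributes $x^p$. By definition $\vartheta_p=\vartheta_{p,Q}$ for $Q\in C^+$. In general $\vartheta_{p,Q}=\iota_Q(\vartheta_p)$, where $\iota_Q$ is the product of wall-crossings along any generic path from $C^+$ to $Q$.

If $p$ and $Q$ both lie in $C^+$, or both in $C^-$, then $\vartheta_{p,Q}=x^p$. This is [GHKK, Proposition 3.8] applied to $\pm\tilde B$.

**(F3) Clusters** [GHKK, Theorems 0.8 and 4.9]. Each cluster has a *cluster cone*, its $g$-vector cone. At $y=1$, the theta functions of the lattice points of this cone are the cluster monomials of that cluster. The interior of the cone meets no wall, and its boundary is covered by walls. Across each facet lies the cone of the mutated cluster.

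**(F4) Products** [GHKK, Theorem 0.3 and Proposition 6.4]. The coefficient of $y^\nu\vartheta_r$ in $\vartheta_p\vartheta_q$ equals that of $y^\nu x^r$ in $\vartheta_{p,Q}\vartheta_{q,Q}$, for generic $Q$ sufficiently close to $r$.

For a theta-finite seed we set $y=1$. The $\vartheta_p$ then span the algebra $R(\Sigma)$, which depends only on the mutation class. The structure constants are nonnegative integers, and $\vartheta_{p+q}$ occurs in $\vartheta_p\vartheta_q$.

A *toric valuation* of a Laurent ring $\mathbb K[\mathbf z^{\pm1}]$ is one of the form $v(\sum c_mz^m)=\min_{c_m\ne0}\langle w,m\rangle$, with weight $w\in\mathbb Z^N$.

**(F5) Valuative independence** [CMMM, Theorems 1.1 and 1.4]. For a theta-finite seed, the $\vartheta_p$ are linearly independent, and
$$v\Big(\sum c_p\vartheta_p\Big)=\min_{c_p\ne0}v(\vartheta_p)$$
for every toric valuation $v$ of $\mathbb K[\mathbf x^{\pm1}]$.

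## 3. Torus charts

In this section $\Sigma$ is theta-finite, of any rank, and $R=R(\Sigma)$.

**Lemma 3.1.** *All torus charts of $R$ have the same toric valuations.*

*Proof.* Let $\Omega=\bigwedge_i d\log x_i$. We first recall a standard fact. Let $v$ be the order of vanishing along a prime divisor $D$ on a smooth birational model. After a monomial change of coordinates, $v(x_2)=\dots=v(x_N)=0$. So $\Omega$ has at most a simple pole along $D$, with residue
$$v(x_1)\,d\log x_2\wedge\dots\wedge d\log x_N|_D.$$
This is nonzero exactly when $v(x_1)\neq0$ and $x_2,\dots,x_N$ are algebraically independent on $D$. Thus $\Omega$ has a pole along $D$ exactly when $v$ is toric for $\mathbf x$.

Let $L=\mathbb K[\mathbf z^{\pm1}]$ be a torus chart, and write $\Omega=h\bigwedge_i d\log z_i$. Suppose $h\notin L$. Then $\Omega$ has a pole along a divisor of $\operatorname{Spec}L$. The valuation $v$ of this divisor is nonnegative on $R$, and it is toric for $\mathbf x$ with some weight $w\ne0$. But $v(\vartheta_p)\le\langle w,p\rangle<0$ for suitable $p$, a contradiction. Hence $h\in L$.

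Since $\Omega$ has at most simple poles, $v(h)\ge0$ for every toric valuation $v$ of $L$. So $h$ is constant, and the two forms have the same poles. ∎

**Proposition 3.2.** *Let $L=R[1/f]=\mathbb K[\mathbf z^{\pm1}]$ be a torus chart, and let $S=\{m\in\mathbb Z^N:z^m\in R\}$.*

1. *There is an injective linear map $g:\mathbb Z^N\to M$ with $z^m\in\mathbb K^\times\vartheta_{g(m)}$ for all $m\in S$. The convex cone generated by $g(S)$ has nonempty interior, which we denote by $\sigma_L$.*
2. *If $L'$ is a torus chart and $\sigma_L\cap\sigma_{L'}\neq\emptyset$, then $L=L'$.*
3. *The cone $\sigma_L$ meets no wall with $\tilde B\nu\ne0$.*

*Proof.* (1) Let $m\in S$, and let $\vartheta_p$ occur in $z^m$. By (F5) and Lemma 3.1, $v(\vartheta_p)\ge v(z^m)$ for all toric valuations of $L$. So the Newton polytope of $\vartheta_p$ in the variables $\mathbf z$ is $\{m\}$. Put $g(m)=p$.

This map is injective on $S$. It is additive because $\vartheta_{p+q}$ occurs in $\vartheta_p\vartheta_q$. The monoid $S$ generates $\mathbb Z^N$, since $f$ is a scalar multiple of a monomial and $z^mf^j\in R$ for large $j$. This proves (1).

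Below we use that every rational point of $\sigma_L$ has a positive multiple in $g(S)$.

(2) Let $r\in\sigma_L\cap g(S)$, and let $f$ be proportional to $\vartheta_s$. For large $j$ we have $jr-s\in\sigma_L$, so a positive multiple of $jr-s$ lies in $g(S)$. Hence $f$ divides a power of $\vartheta_r$ in $R$. As $\vartheta_r$ is a unit of $L$, we get $L=R[1/\vartheta_r]$. If the two cones meet, we can choose the same $r$ for both charts.

(3) Suppose a wall $\mathfrak d$ with $u=\tilde B\nu\ne0$ meets $\sigma_L$. Choose rational $p,q\in\sigma_L$, strictly on opposite sides of $\nu^\perp$, with $p+q$ in the relative interior of $\mathfrak d$. After scaling both, $p,q\in g(S)$ and $r=p+q+u$ also lies in the relative interior of $\mathfrak d$.

Take a generic point $Q$ very close to $r$, on the side of $p$. The ray $Q+\mathbb R_{\ge0}(q+u)$ meets $\mathfrak d$. So there is a broken line with initial monomial $x^q$ that bends once, on $\mathfrak d$, and ends at $Q$ with a positive multiple of $y^\nu x^{q+u}$. Pair it with the unbent line for $p$. By (F4), $\vartheta_r$ occurs in $\vartheta_p\vartheta_q$. But by (1) this product is a multiple of $\vartheta_{p+q}$, and $r\ne p+q$. ∎

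Thus the cluster monomials of *every* cluster structure on $R$ are scalar multiples of theta functions of $\Sigma$. If $L$ comes from a cluster of $\Sigma$, then $\sigma_L$ is the interior of its cluster cone, by (F3) and Lemma 2.1.

## 4. Proofs of Theorem B and Corollary C

**Lemma 4.1.** *Let $B$ be the matrix of an acyclic quiver. Then every wall has $\tilde B\nu\ne0$. Moreover, the complement of the closure $W$ of the union of the walls is the union of the open cluster cones.*

*Proof.* The scattering diagram is pulled back from $\mathbb R^n$. We regard $\mathbb R^n$ as the space of stability parameters for complex representations of the quiver. Call $\theta\in\nu^\perp$ *general* if it lies on no other rational hyperplane.

By Bridgeland [Br, Theorem 1.5 and §10], the wall-crossing at a general $\theta$ is given by the generating series of Euler characteristics of framed moduli spaces of $\theta$-semistable representations. These spaces are smooth and projective with no odd cohomology [ER], so they have positive Euler characteristic when nonempty. Every semistable representation admits a surjective framing. Hence a general $\theta$ lies on a wall if and only if there is a nonzero $\theta$-semistable representation, or equivalently a $\theta$-stable one.

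It follows that the vector $\nu$ of a wall is proportional to the dimension vector of a stable representation. So its support is connected. If the support is one vertex $k$, then $\tilde B\nu=\nu_kb_k\neq0$. Otherwise let $i$ be a sink of the support. The nonzero terms of $\sum_jb_{ij}\nu_j$ all have the same sign, and there is at least one. Again $\tilde B\nu\ne0$.

A stable representation of dimension vector $\nu$ remains stable under small changes of $\theta$ within $\nu^\perp$. Therefore $W$ is the closure of the set of all $\theta$ admitting a nonzero semistable representation.

By Asai [As, Theorem 3.17], the components of the complement of this set are the open cones of the two-term silting complexes of the path algebra. These complexes correspond, compatibly with mutation, to the cluster-tilting objects of the cluster category [AIR, §4]. Any two such objects are connected by mutations [BMRRT, Proposition 3.5].

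So every component is joined to $C^+$ by a chain of components in which consecutive ones share a facet. By (F3) and induction along the chain, every component is an open cluster cone. ∎

**Proof of Theorem B.** In case (i), take the acyclic seed as the initial one. In both cases $\Sigma$ is theta-finite by [GHKK, Proposition 0.14].

Let $L$ be a torus chart. Then $\sigma_L$ meets an open cluster cone. In case (ii) this follows from density. In case (i) it follows from Lemma 4.1 and Proposition 3.2(3). Now Proposition 3.2(2) proves part (1).

For part (2), write $\Sigma'=(\mathbf z,\tilde B')$. The ring $L=\mathbb K[\mathbf z^{\pm1}]$ is a torus chart. After mutating $\Sigma$ we may assume that $L=\mathbb K[\mathbf x^{\pm1}]$.

By Lemma 2.1(2), the monoid $(R\cap L^\times)/R^\times$ is free on the mutable $x_k$, and also on the mutable $z_k$. After relabelling, $z_k\in R^\times x_k$. Hence $E_k$ and $R[x_j^{-1}:j\ne k]$ are the same for both seeds.

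By Lemma 2.1(1), the binomials $1+x^{b_k}$ and $1+z^{b'_k}$ generate the same ideal of $E_k$. Comparing their terms gives
$$z^{b'_k}=x^{\epsilon_kb_k},\qquad\epsilon_k=\pm1.\tag{4.1}$$
Modulo units this says $b'_{jk}=\epsilon_kb_{jk}$ for $j,k\le n$. Both matrices are sign-skew-symmetric, so $\epsilon_j=\epsilon_k$ whenever $b_{jk}\ne0$.

The exchange relations now give $z_k^*\in R^\times x_k^*$. So the mutated seeds again have the same Laurent ring, and induction finishes the proof. ∎

**Proof of Corollary C.** Part (1) follows from Theorem B(2), by transporting the second seed along the isomorphism.

For part (2), let $\phi$ be an automorphism, and apply the preceding proof to $\phi(\Sigma)$. The units are scalars, so $\phi(x_i)=\lambda_i\bar x_i$ for some relabelled cluster $\bar{\mathbf x}$. Equation (4.1) gives $\lambda^{b_k}=1$ for all $k$, so $\lambda$ is a dilation.

The map $\phi\circ\lambda^{-1}$ sends $\mathbf x$ to $\bar{\mathbf x}$ and respects the exchange relations. It is therefore a cluster automorphism. Dilations are exactly the automorphisms that rescale every cluster variable. So they form a normal subgroup, which meets $\operatorname{Aut}_{\rm cl}$ trivially. ∎

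## 5. A characterization of the theta basis

From now on $\Sigma$ is theta-finite of full rank. Then $\nu$ is determined by $\tilde B\nu$, and we omit $y$. Let
$$P=M\cap\tilde B\,\mathbb Q_{\ge0}^n,\qquad|\tilde B\nu|=\textstyle\sum_k\nu_k.$$
We call $|u|$ the *order* of $u\in P$. Only finitely many $u$ have order below a given bound.

A basis $(\eta_m)_{m\in M}$ of $R$ is *pointed* if each $\eta_m$ is $x^m$ plus a combination of monomials $x^{m+u}$ with $u\in P\setminus0$. The theta basis is pointed. By triangularity, a Laurent polynomial with exponents in $m_0+P$ has a unique, possibly infinite, expansion in the $\eta_m$ with $m\in m_0+P$. For an element of $R$, this is its usual finite expansion.

### 5.1. Poisson brackets

A skew-symmetric form $\Lambda:M\times M\to\mathbb K$ defines a bracket
$$\{x^m,x^{m'}\}=\Lambda(m,m')x^{m+m'}.$$
Call $\Lambda$ *compatible* if $\Lambda(b_k,e_j)=0$ for all $j\ne k$. Then $\Lambda(b_k,m)=\pi_km_k$ for some scalars $\pi_k$, possibly zero.

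Skew-symmetry gives $\pi_kb_{kl}=-\pi_lb_{lk}$, so $\pi_k/d_k$ is constant on each component of $B$. Hence, for a wall with exponent $u=\tilde B\nu$, the form $\Lambda(u,\cdot)$ is a multiple of $\rho$. This gives
$$\rho(m)\Lambda(u,m')+\rho(m')\Lambda(m,u)=0,$$
which is the condition for the wall-crossing to preserve the bracket. So every $\iota_Q$ preserves it.

There is a rational compatible form with $\pi_k=d_k$. To construct one, extend $b_1,\dots,b_n$ to a basis of $M_{\mathbb Q}$ and declare the added vectors mutually orthogonal. We call such a form *standard*.

### 5.2. Asymptotically toric bases

An *arrangement* is a finite set of rational linear hyperplanes in $M_{\mathbb R}$. Its *cells* are the components of the complement. A statement holds for *$q$ deep in a cell $\tau$* if it holds for all $q\in\tau\cap M$ sufficiently far from $\partial\tau$.

**Definition.** Suppose the bracket of $\Lambda$ preserves $R$. A basis $(\eta_m)_{m\in M}$ of $R$ is **asymptotically toric** if for all $p,s\in M$ there is an arrangement such that, for each cell $\tau$ and $q$ deep in $\tau$:

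- **(a)** $[\{\eta_p,\eta_q\}:\eta_{q+s}]=\Lambda(s,q)\,[\eta_p\eta_q:\eta_{q+s}]$;
- **(b)** $[\eta_p\eta_q:\eta_{q+s}]=0$ if $s\in\bar\tau$ and $s\ne p$.

Both conditions persist when the arrangement is enlarged or the basis elements are rescaled.

**Lemma 5.1.** *For any compatible $\Lambda$, the bracket preserves $R$ and the theta basis is asymptotically toric.*

*Proof.* Let $\mathcal H_\kappa$ be the arrangement spanned by the walls whose exponents have order at most $\kappa$. Let $\tau$ be a cell, let $Q\in\tau$ be generic, and let $r\in\bar\tau\cap M$. We use an observation from the proof of [GHKK, Proposition 6.4]:
$$x^r\text{ does not occur in }\vartheta_{r-u,Q}\quad\text{if }u\in P\text{ and }0<|u|\le\kappa.\tag{5.1}$$
Indeed, a contributing broken line would have its last bend on $\mathcal H_\kappa$. But its last segment lies in $Q+\mathbb R_{\ge0}r\subseteq\tau$.

Consequently, if $F$ has exponents in $m_0+P$, and $r\in m_0+P$ satisfies $|r-m_0|\le\kappa$, then
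$$[F:\vartheta_r]=[\iota_QF:x^r].\tag{5.2}$$

Apply this to $\vartheta_p\vartheta_q$ and $\{\vartheta_p,\vartheta_q\}$, with $m_0=p+q$. Suppose $\vartheta_r$ does not occur in the product. By positivity, no exponents of $\vartheta_{p,Q}$ and $\vartheta_{q,Q}$ add up to $r$. So $\vartheta_r$ does not occur in the bracket either. Thus the bracket has a finite expansion and lies in $R$.

Now fix $p,s$. If $s-p\notin P$, all coefficients in (a) and (b) vanish. Otherwise take $\kappa=|s-p|$, and let $q$ be deep in a cell $\tau$ of $\mathcal H_\kappa$.

By (5.1), $\vartheta_{q,Q}$ has no term $x^{q+u}$ with $0<|u|\le\kappa$. Also $q+s\in\tau$. So (5.2) gives
$$[\vartheta_p\vartheta_q:\vartheta_{q+s}]=[\vartheta_{p,Q}:x^s],\qquad[\{\vartheta_p,\vartheta_q\}:\vartheta_{q+s}]=\Lambda(s,q)\,[\vartheta_{p,Q}:x^s].\tag{5.3}$$
This proves (a). Condition (b) follows from (5.1) with $r=s$. ∎

**Proposition 5.2.** *Let $\Lambda$ be standard. Let $(\eta_m)$ be a pointed, asymptotically toric basis of $R$ with $\eta_m=\vartheta_m$ for all $m\in M\cap(C^+\cup C^-)$. Then $\eta_m=\vartheta_m$ for all $m$.*

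*Proof.* Suppose not. Choose $u\in P\setminus0$ of least order such that the function
$$a(m)=[\eta_m:\vartheta_{m+u}]$$
is not identically zero. Put $\ell=\Lambda(u,\cdot)$. This rational linear form vanishes on $u$. It is positive on the interior of $C^+$ and negative on the interior of $C^-$.

For $p,q\in M$, put $r=p+q+u$. Compute the coefficient of $\vartheta_r$ in $\eta_p\eta_q$ in two ways: by expanding the two factors in the theta basis, and by first expanding the product in the basis $\eta$. Do the same for the bracket. By the minimality of $u$, we obtain
$$[\eta_p\eta_q:\eta_r]-[\vartheta_p\vartheta_q:\vartheta_r]=a(p)+a(q)-a(p+q),\tag{5.4}$$
$$[\{\eta_p,\eta_q\}:\eta_r]-[\{\vartheta_p,\vartheta_q\}:\vartheta_r]=a(p)\Lambda(p+u,q)+a(q)\Lambda(p,q+u)-a(p+q)\Lambda(p,q).\tag{5.5}$$

Let $\mathcal G_p$ be an arrangement that works for both bases and the pair $(p,s)$ with $s=p+u$. For $q$ deep in one of its cells, condition (a) says that (5.5) equals $\Lambda(p+u,q)$ times (5.4). This simplifies to
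$$a(p+q)\,\ell(q)=a(q)\,\ell(p+q).\tag{5.6}$$

Let $\mathcal G$ be the union of $\mathcal G_{e_1},\dots,\mathcal G_{e_N}$, the hyperplane $\ker\ell$, and the coordinate hyperplanes. Let $\tau$ be a cell of $\mathcal G$. By (5.6), $a/\ell$ takes the same value at $q$ and $q+e_i$ for $q$ deep in $\tau$. By convexity, any two sufficiently deep lattice points are joined by a lattice path of deep points. Hence there is a constant $t_\tau$ with
$$a(q)=t_\tau\ell(q)\quad\text{for }q\text{ deep in }\tau.$$

Now let $p$ be any lattice point with $p+u\in\bar\tau$. Choose a cell $\tau_1\subseteq\tau$ of $\mathcal G\cup\mathcal G_p$ whose closure contains $p+u$. For $q$ deep in $\tau_1$, condition (b) makes the left side of (5.4) zero. Therefore
$$a(p)=a(p+q)-a(q)=t_\tau\ell(p)\quad\text{whenever }p+u\in\bar\tau.\tag{5.7}$$

Suppose two cells $\tau,\tau'$ share a facet not contained in $\ker\ell$. Choose $p$ so that $p+u$ lies on this facet and $\ell(p)=\ell(p+u)\ne0$. Then (5.7) gives $t_\tau=t_{\tau'}$. So $t_\tau$ depends only on the sign of $\ell$ on $\tau$.

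By hypothesis, $t_\tau=0$ for the cells in $C^+$ and for those in $C^-$. These cells realize both signs, so all $t_\tau$ vanish. By (5.7), $a=0$, a contradiction. ∎

### 5.3. The negative chamber

The next lemma is immediate if there is a reddening sequence, since $C^-$ is then a cluster cone.

**Lemma 5.3.** *There is a torus chart of $R$ in which every $\vartheta_m$ with $m\in C^-\cap M$ is a unit.*

*Proof.* Fix a generic $Q\in C^-$ and put $\xi_i=\iota_Q^{-1}(x_i)$. By (F2), $\vartheta_m=\xi^m$ for $m\in C^-\cap M$. So the $\xi_i$ are algebraically independent rational functions.

It suffices to show that every $\vartheta_{p,Q}$ is a finite sum. Then $R\subseteq\mathbb K[\xi^{\pm1}]$, and this ring is obtained from $R$ by inverting $\prod_{k\le n}\vartheta_{-e_k}$.

Wall-crossings preserve $\Omega$, so $\det(\partial\log\xi_i/\partial\log x_j)=1$. For $w\in\mathbb R^N$, let $v_w$ be the monomial valuation of weight $w$ in $\mathbf x$, and put $\psi(w)=(v_w(\xi_i))_i$. The map $\psi$ is continuous and is linear on the cones of a finite fan.

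Taking leading terms in the determinant at a generic $w$ shows that every linear piece of $\psi$ has determinant $1$. Hence $\psi:\mathbb R^N\to\mathbb R^N$ is proper and has positive degree. It is therefore surjective.

Suppose $x^s$ occurs in $\vartheta_{p,Q}$. The interior of $C^-$ lies in a single cell of every $\mathcal H_\kappa$. So by (5.3), $\vartheta_{q+s}=\xi^{q+s}$ occurs in $\vartheta_p\xi^q$ for $q$ deep in $C^-$. By positivity, $v_w(\xi^{q+s})\ge v_w(\vartheta_p\xi^q)$. That is,
$$\langle\psi(w),s\rangle\ge v_w(\vartheta_p)\quad\text{for all }w.$$
Choosing $w$ with $\psi(w)=\pm e_i$ bounds every coordinate of $s$. ∎

## 6. Proof of Theorem A

Use $\phi$ to identify $R(\Sigma')$ with $R=R(\Sigma)$. Write $\Sigma'=(\mathbf z,\tilde B')$, and use primes for the objects attached to it. By Lemma 3.1, $\mathbf x$ and $\mathbf z$ have the same toric valuations.

**Step 1: the bases are triangularly related.** Take Newton polytopes with respect to $\mathbf x$. By (F5), if an element of either theta basis occurs in $F\in R$, then its polytope lies in that of $F$.

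Distinct $\vartheta_m$ have distinct polytopes, because the basis is pointed. The same holds for the $\vartheta'_m$, because the polytope in either chart is equivalent to the list of all toric valuations.

For a lattice polytope $\Pi$, consider the space of elements of $R$ with polytope contained in $\Pi$, modulo the span of those with strictly smaller polytope. For either theta basis, the elements with polytope exactly $\Pi$ give a basis of this quotient.

So there is a bijection $T:M\to M'$ such that $\vartheta_m$ and $\vartheta'_{Tm}$ have the same polytope. Moreover, there are $c_m\in\mathbb K^\times$ such that
$$\eta_m=c_m^{-1}\vartheta'_{Tm}$$
equals $\vartheta_m$ plus a combination of $\vartheta_r$ with strictly smaller polytopes. Each such $r$ lies in $m+(P\setminus0)$. Thus $(\eta_m)$ is pointed.

For $m\in C^+\cup C^-$, the function $\vartheta_m$ is a unit in a torus chart, by (F2) and Lemma 5.3. By Proposition 3.2 applied to $\Sigma'$, it is proportional to a theta function of $\Sigma'$. Hence $\eta_m=\vartheta_m$ for these $m$.

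**Step 2: $T$ is piecewise linear.** Fix a toric valuation $v$ and put $h(m)=v(\vartheta_m)\in\mathbb Z$. By (F4) and (F5), $h(p+q)\ge h(p)+h(q)$.

Multiplying all exponents along a broken line by a positive integer $j$ gives a broken line with the same path. So $h(jm)\le jh(m)$, and therefore equality holds. Thus $h$ extends to a concave, positively homogeneous, Lipschitz function on $M_{\mathbb R}$.

Such a function, being integral on $M$, is a minimum of finitely many integral linear forms. This is Thurston's lemma, and we recall the argument (see [dlS]). Let $\beta$ be the differential of $h$ at a point $\zeta$ of differentiability. Choose $q_j\in M$ at bounded distance from $j\zeta$. Then $h(q_j+e_i)-h(q_j)\to\beta(e_i)$, so $\beta$ is integral. By the Lipschitz bound there are only finitely many such $\beta$, and by concavity $h$ is their minimum.

If $v$ has a weight $w$ in $\mathbf z$ that is nonnegative on $P'$, then
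$$h(m)=v(\vartheta'_{Tm})=\langle w,Tm\rangle.$$
Such weights span the dual space. So there is an arrangement $\mathcal G_0$ such that, on each closed cell, $T$ agrees with a linear map $A:M\to M'$. Each $A$ is injective, because $T$ is.

**Step 3: a common Poisson bracket.** Fix a standard form $\Lambda$ for $\Sigma$. Its bracket preserves $R$, and $v(\{F,G\})\ge v(F)+v(G)$ for all toric valuations $v$. Hence $\{z_i,z_j\}$ is a scalar multiple of $z_iz_j$. So in the coordinates $\mathbf z$, the bracket is given by a skew-symmetric form $\Lambda'$.

Write $z_k^*=z^\alpha(1+z^{b'_k})$, where $\alpha_k=-1$. For $j\ne k$, the element
$$z_j^{-1}\{z_j,z_k^*\}-\Lambda'(e_j,\alpha)z_k^*=\Lambda'(e_j,b'_k)\,z^{\alpha+b'_k}$$
lies in $R[z_i^{-1}:i\ne k]$. By Lemma 2.1(1), it is zero. Thus $\Lambda'$ is compatible with $\Sigma'$. By Lemma 5.1, $(\vartheta'_m)$ is asymptotically toric for $\Lambda'$.

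**Step 4: the bases agree up to scalars.** Fix $p,s\in M$. For each linear piece $A$ of $T$, take the arrangement for $\vartheta'$ and the pair $(Tp,As)$, and pull it back by $A$. Add all these hyperplanes to $\mathcal G_0$.

Let $\tau$ be a resulting cell, with $T=A$ on $\bar\tau$. Then $A\tau$ lies in a cell $\tau'$ of the arrangement for $(Tp,As)$. For $q$ deep in $\tau$, the point $Tq=Aq$ is deep in $\tau'$, and
$$T(q+s)=Aq+As.$$

If $s\in\bar\tau$ and $s\ne p$, then $As=Ts$ lies in $\bar\tau'$ and differs from $Tp$. So (b) for $\vartheta'$ gives (b) for $\eta$.

Likewise, (a) for $\vartheta'$ gives
$$[\{\eta_p,\eta_q\}:\eta_{q+s}]=\Lambda'(As,Aq)\,[\eta_p\eta_q:\eta_{q+s}].$$
When $s=p$, pointedness shows that the two coefficients are $\Lambda(p,q)$ and $1$. So $\Lambda'(Ap,Aq)=\Lambda(p,q)$ for $q$ deep in a cell, and hence for all $q$ by linearity. Since $p$ was arbitrary, $A$ pulls $\Lambda'$ back to $\Lambda$. This proves (a) for $\eta$.

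Proposition 5.2 now applies and gives
$$\vartheta'_{Tm}=c_m\vartheta_m\quad\text{for all }m\in M.$$

**Step 5: construction of the dilation.** Let $L$ be any torus chart, with $g$ and $S$ as in Proposition 3.2. By full rank, $\sigma_L$ meets no wall. By pointedness, $\vartheta_q\vartheta_{q'}=\vartheta_{q+q'}$ for $q,q'\in g(S)$. We claim that
$$\vartheta_{q,Q}=x^q\quad\text{for }q\in g(S)\text{ and generic }Q\in\sigma_L.\tag{6.1}$$

Suppose $x^{q+u}$ occurs in $\vartheta_{q,Q}$, with $u\ne0$. Choose $q'\in g(S)$ with $r=q+q'+u\in\sigma_L$. By positivity, $x^r$ occurs in $\vartheta_{q+q',Q}$. The corresponding broken line bends, but its last segment lies in $Q+\mathbb R_{\ge0}r\subseteq\sigma_L$. This is impossible, which proves (6.1).

Now take $L=\mathbb K[\mathbf z^{\pm1}]$ and put $\tilde z_i=\vartheta_{g(e_i)}$, a scalar multiple of $z_i$. Fix a mutable index $k$ and write $z^{b'_k}=\gamma\,\tilde z^{b'_k}$. We show that $\gamma=1$.

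Let $\vartheta_p$ be the theta function proportional to $z_k^*$. By (6.1) and the exchange relation, for generic $Q\in\sigma_L$ the series $\vartheta_{p,Q}$ is a scalar multiple of a monomial times $1+\gamma x^{g(b'_k)}$.

Let $L_k$ be the chart obtained by mutating $\Sigma'$ at $k$. The cones $\sigma_L$ and $\sigma_{L_k}$ are disjoint by Proposition 3.2(2). Their closures share the facet given by the variables other than $z_k$. Thus they lie on opposite sides of this facet, with $p$ strictly on the side of $\sigma_{L_k}$.

By (6.1), the expansion of $\vartheta_p$ in $\sigma_{L_k}$ is $x^p$. Cross the facet at a general point. By (F1), $\vartheta_{p,Q}$ is $x^p$ times a possibly infinite product of binomials $1+x^u$ with $u\in P\setminus0$. Such a product has exactly two terms only if it has exactly one factor. Its two coefficients are then equal, so $\gamma=1$.

Thus $z_i\mapsto\tilde z_i$ is a dilation $\delta$ of $\Sigma'$. Replacing $\Sigma'$ by its image under $\delta$, we may assume that $z^s=\vartheta_{g(s)}$ for all $s\in S$.

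**Step 6: all scalars are now $1$.** Fix $m\in M$, and choose $q\in S$ with large mutable entries. Then
$$\vartheta_m\vartheta_{g(q)}=c_m^{-1}\vartheta'_{Tm}\,z^q$$
is a combination of monomials $z^s=\vartheta_{g(s)}$ with $s\in S$. The coefficient of $z^{Tm+q}$ is $c_m^{-1}$. By (F4) for $\Sigma$, $c_m^{-1}$ is a positive integer.

On the other hand, the basis element $1=\vartheta_0=\vartheta'_0$ has coefficient $c_mc_{-m}$ in
$$\vartheta'_{Tm}\vartheta'_{T(-m)}=c_mc_{-m}\,\vartheta_m\vartheta_{-m}.$$
By (F4) for $\Sigma'$, $c_mc_{-m}$ is a positive integer. Since $c_m^{-1}$ and $c_{-m}^{-1}$ are also positive integers, $c_m=1$.

This proves the existence of $\delta$. It is unique because a dilation that permutes the theta basis is trivial.

Finally, take $\Sigma'=\Sigma$. The dilations are then exactly the automorphisms fixing every line $\mathbb K\vartheta_m$, so they form a normal subgroup. The automorphisms that permute the basis form a complement $\Gamma$, and they act piecewise linearly on $M$ by Step 2. ∎

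## 7. Remarks on the hypotheses

1. **Frozen variables must be inverted.** Otherwise the relation $xx^*=1+t$, with $t$ frozen, defines the polynomial ring $\mathbb K[x,x^*]$. Its automorphisms preserve no basis, even up to scalars.

2. **Open tori.** If $R$ is noetherian and factorial, every affine open subset of $\operatorname{Spec}R$ is principal. Theorem B then says that every open split torus in the cluster variety is a cluster torus. This can fail without factoriality. Over $\mathbb C$, the surface $xx^*=1+t^2$, $t\ne0$, contains a non-cluster open torus with coordinates $t$ and $(1+it)/x$.

3. **What remains open.** Zhou's example shows that Theorem B does not extend to all theta-finite seeds. We do not know whether it extends to all seeds with a reddening sequence. In full rank, Proposition 3.2 reduces this to showing that every open cone free of walls meets a cluster cone. We also do not treat Theorem A without the full-rank hypothesis.

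## References

- [AIR] T. Adachi, O. Iyama, I. Reiten, *τ-tilting theory*, Compos. Math. 150 (2014).
- [As] S. Asai, *The wall-chamber structures of the real Grothendieck groups*, Adv. Math. 381 (2021).
- [ASS1] I. Assem, R. Schiffler, V. Shramchenko, *Cluster automorphisms*, Proc. Lond. Math. Soc. 104 (2012).
- [ASS2] I. Assem, R. Schiffler, V. Shramchenko, *Cluster automorphisms and compatibility of cluster variables*, Glasg. Math. J. 56 (2014).
- [BP] V. Bazier-Matte, P.-G. Plamondon, *Unistructurality of cluster algebras from surfaces without punctures*, arXiv preprint (2018).
- [BD] J. Blanc, I. Dolgachev, *Automorphisms of cluster algebras of rank 2*, arXiv:1306.0753.
- [Br] T. Bridgeland, *Scattering diagrams, Hall algebras and stability conditions*, Algebr. Geom. 4 (2017).
- [BMRRT] A. Buan, B. Marsh, M. Reineke, I. Reiten, G. Todorov, *Tilting theory and cluster combinatorics*, Adv. Math. 204 (2006).
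- [CLS] İ. Çanakçı, K. Lee, R. Schiffler, *On cluster algebras from unpunctured surfaces with one marked point*, Proc. Amer. Math. Soc. Ser. B 2 (2015).
- [CL] P. Cao, F. Li, *Unistructurality of cluster algebras*, Compos. Math. 156 (2020).
- [CG+] R. Casals, E. Gorsky, M. Gorsky, I. Le, L. Shen, J. Simental, *Cluster structures on braid varieties*, J. Amer. Math. Soc. 38 (2025).
- [CMMM] M.-W. Cheung, T. Magee, T. Mandel, G. Muller, *Valuative independence and cluster theta reciprocity*, arXiv:2505.09585.
- [dlS] M. de la Salle, *On norms taking integer values on the integer lattice*, C. R. Math. 354 (2016).
- [ER] J. Engel, M. Reineke, *Smooth models of quiver moduli*, Math. Z. 262 (2009).
- [Fe] J. Fei, *Theta functions and intrinsic mirrors of Laurent phenomenon algebras*, arXiv:2611.32571.
- [GHKK] M. Gross, P. Hacking, S. Keel, M. Kontsevich, *Canonical bases for cluster algebras*, J. Amer. Math. Soc. 31 (2018).
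- [KY] S. Keel, T. Y. Yu, *The Frobenius structure theorem for affine log Calabi–Yau varieties containing a torus*, Ann. of Math. 198 (2023).
- [MS] J. Marché, C.-L. Simon, *Automorphisms of character varieties*, Ann. H. Lebesgue 4 (2021).
- [Mu1] G. Muller, *Locally acyclic cluster algebras*, Adv. Math. 233 (2013).
- [Mu2] G. Muller, *$\mathcal A=\mathcal U$ for locally acyclic cluster algebras*, SIGMA 10 (2014).
- [Yu] T. Yurikusa, *Density of g-vector cones from triangulated surfaces*, Int. Math. Res. Not. (2020).
- [Zh] Y. Zhou, *Cluster structures and subfans in scattering diagrams*, SIGMA 16 (2020), 013.
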